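\documentclass[preprint,12pt]{elsarticle}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Proof{\noindent{\bf Proof.}~}
\def\qed{\hfill$\square$\medskip}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\bS{\mathbb{S}}
\def\cO{\mathcal{O}}
\def\ii{\mathrm{i}}

\journal{\empty}

\begin{document}

\begin{frontmatter}

\title{The common invariant curve theorem and unbounded solutions for coupled Duffing equations with analytic forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a theorem on the common invariant curves of two twist mappings and apply it to Littlewood's boundedness problem for the system
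$$
\ddot x_i+x_i^{2n+1}+\sum_{j=0}^{2n}a_{ij}(t)x_i^j+\sum_{l\ne i}k_{il}(t)x_l=p_i(t),\qquad 1\le i\le d,
$$
with smooth periodic coefficients and $k_{il}=k_{li}$. Without coupling, all solutions are known to be bounded. We show that for every nonzero coupling and generic forcing $p$ there is a solution whose energy tends to infinity. This holds in the sense of Baire and in the sense of prevalence, and the forcing may be taken smooth, real analytic or entire. No smallness is assumed.
\end{abstract}

\end{frontmatter}

\section{Introduction}

The subject of this paper is the boundedness problem for a system of coupled Duffing equations
\begin{equation}\label{sys}
\ddot x_i+x_i^{2n+1}+\sum_{j=0}^{2n}a_{ij}(t)x_i^j+\sum_{l\ne i}k_{il}(t)x_l=p_i(t),\qquad 1\le i\le d,
\end{equation}
where $n\ge1$ and the functions $a_{ij}$, $k_{il}=k_{li}$, $p_i$ belong to $C^\infty(\bS)$, $\bS=\R/\Z$. The system is Hamiltonian. By Gronwall's inequality for the energy, its solutions exist for all time.

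Littlewood \cite{Lit} asked when a periodically forced nonlinear oscillator has only bounded solutions. Morris \cite{Mor} showed that $\ddot x+2x^3=p(t)$ is such an oscillator. Dieckerhoff and Zehnder \cite{DZ} proved the same for (\ref{sys}) with $d=1$, by means of Moser's twist theorem \cite{Mos}.

Much of the later work examined how far this stability depends on the regularity of the coefficients. The assumptions were lowered in \cite{LL,Liu,Yuan}, while unbounded solutions were found for discontinuous coefficients by Levi and You \cite{LY} and for continuous ones by Wang \cite{Wang}. Li, Liu and Sun \cite{LLS}, whose paper was our starting point, introduced a theorem for mappings with large twist in order to reach $C^1$ coefficients. The exact thresholds are given in a recent preprint of Lai \cite{Lai}, according to which $C^1$ does not suffice in the highest degrees when $n\ge3$. We use no result of these last two papers. For one oscillator, then, instability can come only from rough coefficients.

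All these proofs of boundedness rely on the fact that an invariant curve separates the plane. For $d\ge2$, Yuan, Chen and Li \cite{YCL} proved that most solutions of large energy lie on invariant tori, for polynomial couplings with analytic coefficients; see \cite{Chen} for finite smoothness. These tori do not confine the other solutions, and the question remains whether those are bounded too. Unbounded solutions are known for semilinear systems at resonance \cite{BDP}. They are also known when the motion at high energy is chaotic, through Mather's acceleration mechanism \cite{BT,DLS0,GT0}. Neither case includes (\ref{sys}), which is superlinear and has an integrable high energy limit. As far as we know, no unbounded solution of (\ref{sys}) with smooth coefficients has been found.

We will show that such solutions exist for every coupled system and almost every forcing, however regular the forcing is required to be. Let $X$ be a separable Fr\'echet space of real functions which is continuously embedded in $C^\infty(\bS)$ and dense in $C^0(\bS)$. Examples are $C^\infty(\bS)$, the periodic functions holomorphic in a given strip, and the entire periodic functions.

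We call a subset of $X^d$ \emph{negligible} if it is covered by countably many closed sets $B$, each with the following property: there is a finite-dimensional subspace all of whose translates meet $B$ in a set of Lebesgue measure zero. The complement of a negligible set is residual, hence dense, and it is prevalent \cite{HSY}. By separability, a set is negligible if it is so in a neighbourhood of each of its points.

\begin{theorem}\label{B}
Let $d\ge2$, fix the coefficients $a_{ij},k_{il}$, and let $i$ be an index such that $k_{il}\not\equiv0$ for some $l\ne i$. For every $p\in X^d$ outside a negligible set, system (\ref{sys}) has a solution with
$$
\lim_{t\to+\infty}\big(|x_i(t)|+|\dot x_i(t)|\big)=+\infty,\qquad
\sup_{t\ge0}\sum_{l\ne i}\big(|x_l(t)|+|\dot x_l(t)|\big)<+\infty .
$$
It also has a solution for which $|x(t)|+|\dot x(t)|$ has infinite upper limit and finite lower limit as $t\to+\infty$.
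\end{theorem}

Together with \cite{DZ} this gives a dichotomy.

\begin{corollary}
If all $k_{il}$ vanish identically, then all solutions of (\ref{sys}) are bounded for every $p\in X^d$. Otherwise, the set of $p\in X^d$ for which all solutions are bounded is negligible.
\end{corollary}

For instance, two of Morris's oscillators joined by a spring,
$$
\ddot x_1+2x_1^3+k(x_1-x_2)=p_1(t),\qquad \ddot x_2+2x_2^3+k(x_2-x_1)=p_2(t),
$$
have an escaping solution for each $k\ne0$ and generic entire $p_1,p_2$, which may be arbitrarily small. The theorem does not decide the question for an individual forcing, and it does not treat nonlinear couplings.

The instability is a form of Arnold diffusion \cite{Arn}, and we use the established geometric approach to it. On a normally hyperbolic cylinder one has the inner map and the scattering map of Delshams, de la Llave and Seara \cite{DLS}. Following Moeckel \cite{Moe} and Le Calvez \cite{LeC}, drift occurs if these maps have no common invariant curve. The closest earlier results are those of Gelfreich and Turaev \cite{GT}, who obtained drift along a given compact cylinder with a homoclinic channel for generic analytic symplectic maps, and of Clarke and Turaev \cite{CT}, who treated a noncompact cylinder for convex billiards. The perturbations in those papers can be concentrated near a homoclinic orbit. Here only functions of time may be varied, and they act on the whole phase space. Moreover, the hyperbolic structure is not given and has to be produced.

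Section 2 contains a theorem on common invariant curves which is suited to such perturbations. Theorem \ref{B} is proved in Section 3.

\section{The common invariant curve theorem}

Let $\T=\R/2\pi\Z$. For a function $F$ of $\theta\in\T$ we write $[F]$ for its mean value and $\widehat F=[Fe^{-\ii\theta}]$ for its first Fourier coefficient. Consider two mappings
\begin{equation}\label{maps}
f_j:\quad\left\{\begin{array}{l}
\theta_1=\theta+\alpha_j(J)+\phi_j(\theta,J;\mu),\\[0.1cm]
J_1=J+\psi_j(\theta,J;\mu),
\end{array}\right.\qquad(\theta,J)\in\T\times[-1,1],\quad j=0,1,
\end{equation}
which depend on a parameter $\mu$ near $0\in\R^2$. We assume that they are exact symplectic embeddings with $\partial\theta_1/\partial J>0$. Fix an integer $r\ge1$, write $\alpha_j$ for $\alpha_j(0)$, and put
$$
\beta=\alpha_1-\alpha_0,\qquad\delta=|\beta|^{3r+4},\qquad\dot\psi_j(\theta)=\partial_\mu\psi_j(\theta,0;0)\in\R^2,
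$$
$$
\kappa(\theta)=\dot\psi_1(\theta)+\dot\psi_0(\theta+\alpha_1)-\dot\psi_0(\theta)-\dot\psi_1(\theta+\alpha_0).
$$
The hypotheses are the following.
\begin{itemize}
\item[(A1)] The derivatives of $\alpha_j(\cdot),\phi_j,\psi_j$ of orders $1$ to $r+2$, in all variables, are continuous and bounded by $C_0$.
\item[(A2)] For $\mu=0$ we have $\|\phi_j\|_{C^1}+\|\psi_j\|_{C^1}\le\delta$.
\item[(A3)] $|\sigma\cdot\widehat\kappa|\ge|\beta|^r$ for every unit vector $\sigma\in\R^2$.
\end{itemize}

\begin{theorem}\label{A}
There is $\beta_0=\beta_0(r,C_0)>0$ with the following property. Suppose that (A1)--(A3) hold and $0<|\beta|<\beta_0$. Then, in some neighbourhood of $0\in\R^2$, the parameters $\mu$ for which $f_0$ and $f_1$ have a common invariant Lipschitz graph in $|J|\le\delta$ form a set of Hausdorff dimension at most one.
\end{theorem}

\begin{remark}\label{comm}
If $\phi_j$ and $\psi_j$ vanish for $\mu=0$, the two mappings commute for $\mu=0$, and $\kappa$ is the derivative of $J\circ f_0\circ f_1-J\circ f_1\circ f_0$ with respect to $\mu$ at $\mu=0$, $J=0$. It is then unaffected by a change of coordinates which depends on $\mu$ and is the identity for $\mu=0$.
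\end{remark}

\begin{remark}
Both mappings may vary with $\mu$, and no arithmetic condition is imposed on $\alpha_0,\alpha_1$. The idea of playing several parameters against the one-dimensional family of invariant curves is due to Cheng and Yan \cite{CY} and is also used in \cite{GT}.
\end{remark}

\noindent{\bf Proof of Theorem \ref{A}.}
Put $b=|\beta|$. The constants in $O(\cdot)$ depend only on $r$ and $C_0$. We will show that $\mu$ is a Lipschitz function of the mean height of the common invariant graph.

Let $h_j(\theta,\theta_1;\mu)$ be the generating function of $f_j$, so that $dh_j=J_1\,d\theta_1-J\,d\theta$. Let $M_j(\theta,J;\mu)$ be the value of $\partial_\mu h_j$ at $\theta_1=\theta_1(\theta,J;\mu)$. By exactness $M_j$ is periodic in $\theta$. Differentiating the identity for $dh_j$ with respect to $\mu$ at fixed $(\theta,J)$, we get
\begin{equation}\label{dM}
dM_j=\partial_\mu J_1\,d\theta_1-\partial_\mu\theta_1\,dJ_1 .
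\end{equation}
After adding a linear function of $\mu$ to $h_j$, we have $M_j(0,0;0)=0$.

By the twist condition we can choose a ball around $\mu=0$ so small that, for any $\mu,\mu'$ in it and $|J|\le\delta$, one has $\theta_1(\theta,J;\mu)=\theta_1(\theta,J';\mu')$ with some $|J'|\le2\delta$. Let $\mu\ne\tilde\mu$ be parameters in this ball with common invariant graphs $J=\gamma(\theta)$ and $J=\tilde\gamma(\theta)$ as in the statement. Denote by $\varphi_j,\tilde\varphi_j$ the lifts of the induced circle homeomorphisms. They are increasing and of the form $\theta+\alpha_j+O(\delta)$. Put
$$
\varepsilon=|\tilde\mu-\mu|,\qquad\sigma=(\tilde\mu-\mu)/\varepsilon,\qquad m_j(\theta)=\sigma\cdot M_j(\theta,0;0).
$$
By (\ref{dM}), $\|m_j\|_{C^{r+2}}=O(1)$ and $m_j'=\sigma\cdot\dot\psi_j+O(\delta)$. Moreover, if $\theta_1$ is $\varphi_j(\theta)$ or $\tilde\varphi_j(\theta)$, then
\begin{equation}\label{dh}
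h_j(\theta,\theta_1;\tilde\mu)-h_j(\theta,\theta_1;\mu)=\varepsilon\big(m_j(\theta)+O(\delta)\big).
\end{equation}

\emph{Step 1: two inequalities.} We use the classical fact that orbits on an invariant graph minimize the action. Let $U,\tilde U$ be primitives of $\gamma,\tilde\gamma$ on $\R$, and let
$$
G_j(\theta,\theta_1)=h_j(\theta,\theta_1;\mu)-U(\theta_1)+U(\theta).
$$
The gradient of $G_j$ vanishes on the graph of $\varphi_j$, so $G_j$ equals a constant $g_j$ there. By the twist condition, $\partial_\theta G_j=\gamma(\theta)-J(\theta,\theta_1)$ has the sign of $\theta-\varphi_j^{-1}(\theta_1)$. Hence $G_j\ge g_j$ in the closed region between the graphs of $\varphi_j$ and $\tilde\varphi_j$. The same holds for the corresponding $\tilde G_j$ and $\tilde g_j$. Subtracting, and using (\ref{dh}), we obtain with $W=\tilde U-U$
\begin{equation}\label{ineq}
\begin{array}{l}
\varepsilon\big(m_j(\theta)+O(\delta)\big)\ \ge\ W(\varphi_j(\theta))-W(\theta)+\tilde g_j-g_j,\\[0.15cm]
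\varepsilon\big(m_j(\theta)+O(\delta)\big)\ \le\ W(\tilde\varphi_j(\theta))-W(\theta)+\tilde g_j-g_j.
\end{array}
\end{equation}

\emph{Step 2: cheap and expensive itineraries.} Call $m_j(\theta)$ the cost of applying the $j$-th mapping at $\theta$. For exact rotations, the two orders in which one can apply both mappings cost
$$
T_0(\theta)=m_0(\theta)+m_1(\theta+\alpha_0),\qquad T_1(\theta)=m_1(\theta)+m_0(\theta+\alpha_1).
$$
Since $(T_1-T_0)'=\sigma\cdot\kappa+O(\delta)$, (A3) provides $\theta_*$ such that the functions
$$
B^\pm=\tfrac12(T_0+T_1)\pm\tfrac12(T_1-T_0)\cos(\theta-\theta_*)
$$
satisfy
\begin{equation}\label{gap}
[B^+]-[B^-]\ge b^r/2 .
\end{equation}
Also $\min(T_0,T_1)\le B^\pm\le\max(T_0,T_1)$ and $\|B^\pm\|_{C^{r+2}}=O(1)$.

Let $L_1=\lceil b^{-r-2}\rceil$ and $L_2=\lceil b^{-2r-3}\rceil$, so that $L_1/L_2$ and $L_2\delta$ are $O(b^{r+1})$. Uniformly in $\theta$,
\begin{equation}\label{equi}
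\frac1{L_1}\sum_{i=0}^{L_1-1}B^\pm(\theta+i\beta)=[B^\pm]+O(b^{r+1}).
\end{equation}
Indeed, the harmonics of order $0<|l|\le1/b$ contribute $O(1/(L_1b))$, by summing geometric series. The higher ones contribute $O(\sum_{l>1/b}l^{-r-2})$.

Start from any $\theta$, take $0\le i<L_1$, and apply the following block of mappings:
\begin{itemize}
\item first $\varphi_1$ $i$ times and $\varphi_0$ $L_1-i$ times;
\item then $L_2$ pairs, each consisting of $\varphi_0$ and $\varphi_1$ in some order;
\item finally $\varphi_0$ $i$ times and $\varphi_1$ $L_1-i$ times.
\end{itemize}
Each mapping is used exactly $L_1+L_2$ times. Whatever orders are chosen, the pair with number $l=0,\dots,L_2-1$ begins within $O(L_2\delta)$ of
$$
\theta_{il}=\theta+L_1\alpha_0+i\beta+l(\alpha_0+\alpha_1).
$$
Order this pair according to the smaller of $T_0(\theta_{il})$ and $T_1(\theta_{il})$. The block then costs at most $\sum_lB^-(\theta_{il})+O(L_1+L_2^2\delta)$. By (\ref{equi}), for some $i$ its cost is at most $L_2([B^-]+O(b^{r+1}))$. In the same way, from every starting point there is a block of the mappings $\tilde\varphi_j$ which costs at least $L_2([B^+]-O(b^{r+1}))$.

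\emph{Step 3: conclusion.} Sum the first inequality of (\ref{ineq}) over many consecutive cheap blocks and the second over many consecutive expensive blocks. Divide by the number of blocks and let it tend to infinity. The function $W(\theta)-[\tilde\gamma-\gamma]\,\theta$ is bounded, and one block moves $\theta$ by at most a constant $C_1$ independent of $\mu,\tilde\mu$. With $g=(L_1+L_2)(\tilde g_0-g_0+\tilde g_1-g_1)$ we therefore get
$$
\varepsilon L_2\big([B^-]+O(b^{r+1})\big)\ge g-C_1\big|[\tilde\gamma-\gamma]\big|,
$$
$$
\varepsilon L_2\big([B^+]-O(b^{r+1})\big)\le g+C_1\big|[\tilde\gamma-\gamma]\big|.
$$
For small $b$, subtraction and (\ref{gap}) give
$$
|\tilde\mu-\mu|\le\frac{8C_1}{L_2b^r}\,\big|[\tilde\gamma]-[\gamma]\big| .
$$
Thus the parameters in question form a Lipschitz image of a subset of $\R$.\qed

We next record what the absence of common invariant curves implies. An \emph{invariant curve} will always mean a noncontractible simple closed curve that is mapped onto itself.

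We use Birkhoff's theorem \cite[Chapter I]{Her} for an area preserving twist diffeomorphism of a closed annulus. Let $U$ be an invariant, relatively open set which is homeomorphic to $\T\times(0,1]$ and equals the interior of its closure. Suppose that $U$ contains one boundary circle and that its closure misses the other. Then the frontier of $U$ is a Lipschitz graph, and the Lipschitz constant is locally bounded as the mapping varies in $C^1$. In particular, invariant curves are such graphs. The next lemma is a version of the results of \cite{Moe,LeC}.

\begin{lemma}\label{pseudo}
Let $f,S$ be area preserving diffeomorphisms of a closed annulus which preserve both boundary circles, and let $f$ be a twist mapping. Let $\Gamma,\Gamma'$ be disjoint interior invariant curves of $f$. If the closed region between them contains no common invariant curve of $f$ and $S$, then it contains points $z_0\in\Gamma,z_1,\dots,z_l\in\Gamma'$ with $z_{i+1}\in\{f(z_i),S(z_i)\}$.
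\end{lemma}

\Proof By symmetry we may suppose that $\Gamma$ lies below $\Gamma'$. Let $D_0$ be the closed region below $\Gamma$ and put $D_{i+1}=D_i\cup f(D_i)\cup S(D_i)$. Each $D_i$ is connected and is the closure of its interior.

Suppose that no $D_i$ meets $\Gamma'$. The closure $D$ of their union is mapped into itself by $f$ and $S$. Since area is preserved and $D$ is the closure of its interior, it is mapped onto itself. Birkhoff's theorem applies to the component of the complement of $D$ which contains the upper boundary. Its frontier is a common invariant curve between $\Gamma$ and $\Gamma'$, a contradiction.

Let $l$ be the first index with $D_l\cap\Gamma'\ne\emptyset$. Then $D_{l-1}$ and $f(D_{l-1})$ lie strictly below $\Gamma'$. By preservation of area, $S^{-1}(\Gamma')$ does not. Hence $\Gamma'\not\subset D_l$, and $\Gamma'$ contains a point $z_l\in\partial D_l\setminus D_{l-1}$. With $D_{-1}=\emptyset$, each point of $\partial D_i\setminus D_{i-1}$ is the image under $f$ or $S$ of a point of $\partial D_{i-1}\setminus D_{i-2}$. This yields $z_{l-1},\dots,z_0$.\qed

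\section{The proof of Theorem \ref{B}}

We let the last oscillator have large amplitude while the others remain bounded. The proof has five parts:
\begin{itemize}
\item averaging over the fast angle;
\item construction of an invariant cylinder carrying two mappings $f$ and $S$, given a homoclinic solution of the bounded oscillators;
\item existence of such a solution for generic forcing;
\item removal of the common invariant curves of $f$ and $S$ by Theorem \ref{A};
\item construction of the unbounded solutions.
\end{itemize}
In the first three parts the coupling may vanish and $d$ may equal $1$.

\subsection{Canonical transformations}

Let $V_i(x,t)=\frac{x^{2n+2}}{2n+2}+\sum_j\frac{a_{ij}(t)}{j+1}x^{j+1}$; primes on $V_i$ denote derivatives in $x$. Put $y_i=\dot x_i$, $m=d-1$, and
$$
u=(x_1,\dots,x_m),\quad v=(y_1,\dots,y_m),\quad w=(u,v),\quad k=(k_{1d},\dots,k_{md}).
$$
The Hamiltonian of (\ref{sys}) is
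$$
H=\tfrac12y_d^2+V_d(x_d,t)-p_d(t)x_d+x_d\,k(t)\cdot u+K_0(w,t),
$$
where $K_0$ is the Hamiltonian of the first $m$ oscillators alone, with their forcing.

Let $(\theta,I)\in\T\times\R^+$ be the angle and action of $H_0=\frac12y_d^2+\frac1{2n+2}x_d^{2n+2}$, and put $A=I^{1/(n+2)}$. Then
$$
x_d=A\,C(\theta),\qquad H_0=c_0A^{2n+2},\qquad\partial_IH_0=c_1A^n
$$
with $c_0,c_1>0$. The function $C$ is even, decreases on $[0,\pi]$, and satisfies $C(\theta+\pi)=-C(\theta)$. Hence $[C]=0$ and $\widehat C>0$. Define $C_2$ by $c_1^2C_2''=-C$ and $[C_2]=0$; then $\widehat{C_2}>0$.

We write $F=\cO(A^a)$, and say that $F$ has order $a$, if $F$ has an asymptotic expansion $\sum_{j\le a}F_j(\theta,w,t)A^j$ as $A\to\infty$. The expansion is required to be uniform for bounded $w$ and differentiable term by term, with coefficients that are smooth, periodic in $\theta$ and $t$, and polynomial in $w$. A monomial of positive degree in $w$ is called \emph{mixed}. The Poisson bracket is
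$$
\{F,G\}=(F_\theta G_I-F_IG_\theta)+(F_u\cdot G_v-F_v\cdot G_u).
$$
Its first part lowers the sum of the orders by $n+2$.

\begin{proposition}\label{NF}
Fix a large integer $N$ and a ball in the space of $w$. For large $I$ there is a canonical transformation, $1$-periodic in $t$ and continuous in $p\in C^\infty(\bS)^d$, after which
\begin{equation}\label{nf}
H=\bar H+R,\qquad\bar H=h_0(I,t)+K(w,t)+h_1(I,w,t),\qquad R=\cO(A^{-N}).
\end{equation}
Here $h_0=H_0+\cO(A^{2n+1})$ and $h_1=\cO(A^{-1})$ are Laurent polynomials in $A$, all terms of $h_1$ are mixed, and
$$
K=K_0+b(t)\,k(t)\cdot u
$$
with $b\in C^\infty(\bS)$ independent of $p$. The old and new values of $\theta$, $\log I$ and $u$ differ by $\cO(A^{-1})$, and those of $v$ by $\cO(1)$. The original positions, as functions of the new variables, satisfy
\begin{equation}\label{pos}
x_d=AC(\theta)+\cO(1),\qquad x_i-[x_i]=A^{1-2n}k_{id}(t)C_2(\theta)+\cO(A^{-2n})\quad(i\le m).
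\end{equation}
\end{proposition}

\Proof We average as in \cite{DZ}, taking $a=2n+1,2n,\dots,1-N$ in turn. Suppose that $H-[H]=A^aG+\cO(A^{a-1})$. Define $\chi$ by $c_1\chi_\theta=A^{a-n}G$ and $[\chi]=0$, and transform by the time-one map of $\chi$ with $t$ frozen. With $\mathcal L=\{\cdot,\chi\}$, the new Hamiltonian has the expansion
\begin{equation}\label{lie}
\sum_{j\ge0}\frac{\mathcal L^jH}{j!}-\sum_{j\ge0}\frac{\mathcal L^j\partial_t\chi}{(j+1)!}.
\end{equation}
The term $\{H_0,\chi\}$ cancels $A^aG$. All other new terms which come from $\partial_t\chi$ or from the first part of the bracket have order at most $a-1$. For the second part of the bracket there are three cases.

If $a\ge2$, then $\chi$ depends neither on $w$ nor on $p$. After these steps the mixed terms are those of $K_0+(AC+C_*(\theta,t)+\cO(A^{-1}))\,k\cdot u$, with $C_*$ independent of $p$.

If $a=1$, then $\chi$ is affine in $u$ and independent of $v$. Its flow fixes $u$ and changes $v$ by $\cO(A^{1-n})$. The second part of the bracket is $-\chi_u\cdot\partial_v$, and it produces terms of order at most $1-n\le0$. The new terms which can have order $0$ are $\chi_\theta$ times a function of $(I,t)$, $-\partial_t\chi$, $-v\cdot\chi_u$ and $\frac12|\chi_u|^2$. The first three have mean zero, and the last is not mixed.

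If $a\le0$, all mixed terms have order at most $0$, so the second part of the bracket produces terms of order at most $a-n$.

This proves (\ref{nf}) with $b=[C_*]$. The estimates for the change of variables follow from the orders of the functions $\chi$, and they give the formula for $x_d$.

To prove the second formula in (\ref{pos}), let $\bar D=\partial_t+\{\cdot,\bar H\}$. For $i\le m$ the $i$-th equation of (\ref{sys}) reads
\begin{equation}\label{eom}
\bar D^2x_i+V_i'(x_i,t)+\sum_{l\ne i}k_{il}x_l=p_i+\cO(A^{n-N}).
\end{equation}
Since $\bar D$ commutes with taking the mean, $\bar D^2(x_i-[x_i])=-k_{id}AC+\cO(1)$. The leading part of $\bar D$ is $c_1A^n\partial_\theta$, which is injective on functions of mean zero. Comparison of the leading terms gives the formula.\qed

Note that $K$ describes a system of the form (\ref{sys}) with $m$ oscillators and forcing $(p_1,\dots,p_m)$, whose coefficients do not depend on $p$.

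We will need to know how $h_1$ depends on $p_d$. Replace $p_d$ by $p_d+sq(t)$ with $s\in\R$. The coefficients of $h_1$ are then polynomials in $s$. To a monomial containing $s^iA^a$ we give the \emph{weight} $a+i(2n+1)$.

\begin{lemma}\label{weight}
There are an integer $j\ge1$ and a number $c_2\ne0$, depending only on $n$, such that the following holds with $\ell=j(2n+1)-1$ and $N>\ell$. All monomials of $h_1$ have weight at most $1$. Those of weight $1$ have degree at least $j$ in $s$, and those of weight $1$ and degree $j$ add up to $c_2(sq)^jA^{-\ell}\,k\cdot u$.
\end{lemma}

\Proof We claim that at every step the unmixed terms of $H$ have weight at most $2n+2$, the mixed terms have weight at most $1$, and the mixed terms of weight $1$ depend on $w$ only through a factor $k\cdot u$. Call a term \emph{extremal} if it attains its bound. At the start the claim holds, and the extremal terms are $H_0+(k\cdot u-sq)AC$.

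The bounds for $\chi$ are smaller by $n$. Hence the first part of the bracket in (\ref{lie}) respects the bounds. It gives an extremal term only when both factors come from extremal terms and at most one of them is mixed. The term $\partial_t\chi$ is below the bounds. The second part of the bracket gives weight at most $2-n$, and it vanishes when both factors come from extremal terms, so it gives weight at most $0$. This proves the claim.

It also shows how to compute the extremal terms. One applies the same procedure to $H_0+\lambda x_d$ with a constant $\lambda$, substitutes $\lambda=k\cdot u-sq$, and keeps the terms of degree at most one in $u$.

For $H_0+\lambda x_d$ the transformations preserve the area enclosed by a curve. The procedure therefore yields the expansion of the energy as a function of the action. By scaling, this function is $A^{2n+2}\mathcal E(\lambda A^{-2n-1})$, where $\mathcal E$ is even and analytic near $0$. It is not constant: for $c>0$ the area of $\{H_0+\lambda x_d\le c\}$ is analytic in $\lambda\in\R$ and tends to infinity with $\lambda$. So the mixed terms of weight $1$ are those of the expansion of
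$$
A\,\mathcal E'(-sqA^{-2n-1})\,k\cdot u .
$$
We take for $j$ the order of the zero of $\mathcal E'$ at $0$.\qed

\subsection{The invariant cylinder}\label{cyl}

Assume that $K$ has a hyperbolic $1$-periodic solution $w^0$. In the statements which involve $w^1$, $\beta$ or $S$, assume also that $w^0$ has a transverse homoclinic solution $w^1$.

For the Hamiltonian $\bar H$ the action $I$ is constant, and $w$ obeys a perturbation of the system $K$ which is analytic in $1/A$. By the implicit function theorem, $w^0$ and $w^1$ continue to solutions $w^0_I$ and $w^1_I$. They are analytic in $1/A$ near $0$, and so is $w^1_I-w^0_I$ in a norm $\sup_te^{c|t|}|\cdot|$ with $c>0$. Define
$$
\alpha(I)=\int_0^1\partial_I\bar H(I,w_I^0(t),t)\,dt,
$$
\begin{equation}\label{beta}
\beta(I)=\int_\R\Big(\partial_Ih_1(I,w^1_I(t),t)-\partial_Ih_1(I,w^0_I(t),t)\Big)dt .
\end{equation}
Then $A^{-n}\alpha$ and $I\beta$ are analytic in $1/A$, and
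\begin{equation}\label{ab}
\alpha\sim c_1A^n,\qquad\alpha'\sim\frac{nc_1}{n+2}A^{-2},\qquad\beta=O(A^{-n-3}),\qquad\beta'=O(A^{-2n-5}).
\end{equation}

Fix a large $I_*$, with corresponding value $A_*$. In the window $|I-I_*|\le10$ consider the Hamiltonian
\begin{equation}\label{cut}
\bar H+\zeta(I-I_*)\big(\tau A_*^NR+\mu\cdot Q\big),\qquad\tau\in\R,\quad\mu\in\R^2 .
\end{equation}
Here $\zeta$ is a fixed smooth function supported in $(-9,9)$ and equal to $1$ on $[-8,8]$. The function $Q=(Q_1,Q_2)$ is smooth and $1$-periodic in $t$, and it is bounded, with each of its derivatives in $(\theta,I,w)$, independently of $I_*$.

Let $P$ be the time-one map of (\ref{cut}). It preserves $I$ near the ends of the window. When $1/I_*$, $\tau$ and $\mu$ are small, $P$ is close, with any prescribed number of derivatives, to the product of a rigid rotation of the annulus and the time-one map of $K$. In this situation the theory of normal hyperbolicity \cite{Fen,HPS} and of the scattering map \cite{DLS} gives the following facts, for any fixed order of smoothness.
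\begin{itemize}
\item[(N1)] $P$ has a normally hyperbolic invariant annulus $\Lambda$, which is a graph over $(\theta,I)$. It consists of all orbits along which $w$ stays near $w^0$ for all time. We write $f=P|_\Lambda$.
\item[(N2)] The manifolds $W^{s}(\Lambda)$ and $W^u(\Lambda)$ are smoothly and invariantly foliated by the strong fibres $W^s(z)$ and $W^u(z)$, $z\in\Lambda$.
\item[(N3)] Each $W^u(z)$ contains exactly one point of $W^s(\Lambda)$ along whose solution $w$ stays near $w^1$. It lies in a fibre $W^s(S(z))$, which is transverse to $W^u(\Lambda)$ there. This solution approaches the solution through $z$ as $t\to-\infty$ and the one through $S(z)$ as $t\to+\infty$, with uniform exponential bounds.
\item[(N4)] The symplectic form restricts to an area form on $\Lambda$, and $f$ and $S$ are diffeomorphisms preserving it. The graph $\Lambda$, the homoclinic points and the mappings $f,S$ are smooth in $(\theta,I,\tau,\mu)$, with derivatives bounded independently of $I_*$.
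\end{itemize}

For $\tau=0$ and $\mu=0$ we have $\Lambda=\{w=w_I^0(0)\}$, the area form is $d\theta\wedge dI$, and
\begin{equation}\label{model}
f(\theta,I)=(\theta+\alpha(I),I),\qquad S(\theta,I)=(\theta+\beta(I),I).
\end{equation}
By Stokes' theorem the total area of $\Lambda$ does not depend on the parameters. Integrating its density we obtain symplectic coordinates $(\vartheta,J)\in\T\times[-10,10]$ on $\Lambda$. They are smooth in the parameters and equal $(\theta,I-I_*)$ when these vanish. In these coordinates $f$ and $S$ are exact, because they preserve the boundary circles.

Now take $\tau=A_*^{-N}$ and $\mu=0$. By (N4), $f$ and $S$ differ from (\ref{model}) by $O(A_*^{-N})$, with any fixed number of derivatives and in either system of coordinates. By (\ref{ab}), $f$ and $f\circ S$ are positive twist mappings.

The twist is of size $A_*^{-2}$, so the error is an arbitrarily high power of the twist when $N$ is large. The twist theorem with its measure estimate \cite{Mos,Pos,Sha} then gives the following statement for large $N$ and $I_*$. In each annulus of width $1/2$ inside $|I-I_*|\le8$, a set of positive area is filled by invariant curves on which $f$ is conjugate to an irrational rotation. We call them \emph{KAM curves}.

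These curves keep the orbits on $\Lambda$ which start in $|I-I_*|\le6$ inside the region where $\zeta=1$. The same holds for the associated homoclinic solutions, whose action stays close to that of the solutions they approach. All of these are thus solutions of (\ref{sys}). By the uniqueness in (N1) and (N3), the objects obtained from overlapping windows agree. We obtain $\Lambda$, $f$ and $S$ for system (\ref{sys}) itself, on a half-infinite cylinder $I\ge I_0$. They depend continuously on $p$, and $I_0$ is locally uniform in $p$.

\begin{lemma}\label{flat}
On an invariant curve of $f$ which meets $|I-I_*|\le1$, the oscillation of $I$ is $O(A_*^{2-N/2})$.
\end{lemma}

\Proof The curve cannot cross a KAM curve, so it lies in the window. After $l$ iterations the lifted angle of a point $(\theta,I)$ on it is $\theta+l\alpha(I)+O(l^2A_*^{-N})$. Since $f$ preserves the order on the curve, two lifted angles which differ by at most $2\pi$ continue to do so. Taking $l=\lceil A_*^{N/2}\rceil$, we see that the oscillation of $\alpha(I)$ is $O(A_*^{-N/2})$. Now use (\ref{ab}).\qed

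\subsection{Homoclinic solutions for generic forcing}

An analytic forcing cannot be changed locally. We therefore work first in $E=C^0(\bS)^d$ and return to $X^d$ by analytic dependence on $p$. This device goes back to Broer and Tangerman \cite{BrT}. We need it in the following form.

\begin{lemma}\label{transfer}
Let $G_1,G_2,\dots$ be real analytic functions of $(s,p)$ on an open subset of $\R^\nu\times E$. At least one of the following holds.
\begin{itemize}
\item[(i)] The set of $p\in X^d$ for which the functions $G_j(\cdot,p)$ have a common zero is negligible.
\item[(ii)] There is an analytic map $s(p)$ on a ball of $E$ such that $G_j(s(p),p)\equiv0$ for all $j$.
\end{itemize}
\end{lemma}

\Proof Let $\mathcal G$ be the algebra over $\mathbb Q$ generated by $1$, the coordinates $s_i$, and the $G_j$ with all their derivatives in $s$. It is countable. Fix $p$ for which a common zero exists. Choose a common zero $s$ and functions $g_1,\dots,g_l\in\mathcal G$ which vanish at $(s,p)$ and have independent $s$-gradients there, with $l$ as large as possible among all such choices. We claim that $l=\nu$.

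If $l<\nu$, the equations $g_i(\cdot,p)=0$ define near $s$ a connected analytic manifold $M$ of positive dimension. By Cramer's rule, its tangent spaces are spanned by tangent vector fields with coefficients in $\mathcal G$. Suppose that some $G_j|_M$ has a zero of finite order $o$ at $s$. Applying $o-1$ suitable fields to $G_j$, we get an element of $\mathcal G$ which vanishes at $s$ and has nonzero differential along $M$. This contradicts the maximality of $l$. Thus $M$ consists of common zeros. But at some point of $M$, some coordinate $s_i$ has a rational value and nonzero differential along $M$. This again contradicts maximality, and the claim follows.

By the implicit function theorem and separability, the set in (i) is covered by countably many sets $\{p:\ G_j(s(p),p)=0\ \mbox{for all }j\}$, where $s(p)$ is analytic on a ball of $E$. If (ii) fails, each of them lies in the zero set of an analytic function $g\not\equiv0$ on that ball. Let $p\in X^d$ be a zero of $g$. Since $X^d$ is dense in $E$, there are $q\in X^d$ and $i\ge1$ with $\partial_q^ig\ne0$ near $p$. In this neighbourhood, the zeros of $g$ on each line parallel to $q$ are isolated. Hence (i) holds.\qed

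Write $z=(x,y)\in\R^{2d}$ and $\pi z=(x_d,y_d)$. By a \emph{connection} we mean a homoclinic or heteroclinic solution $z(t)$ between hyperbolic $1$-periodic solutions. A bounded solution $\xi(t)$ of the variational equation along a connection decays exponentially, and the connection is transverse exactly when $\xi=0$ is the only one. We call the connection \emph{visible} if $\pi z(0)$ is not in the closure of $\{\pi z(l):l\in\Z,\ l\ne0\}$.

For a function $F(z,t)$ define
\begin{equation}\label{YZ}
\begin{array}{l}
\displaystyle Y_F(t)=\sum_{l\in\Z}\partial_zF(z(t+l),t)\,\xi(t+l),\\[0.4cm]
\displaystyle Z_F(\omega,t)=\sum_{l\in\Z}e^{\ii l\omega}\big(F(z(t+l),t)-F(z^0(t),t)\big).
\end{array}
\end{equation}
In the second formula $\omega\in\R$, and $z$ is homoclinic to $z^0$. A \emph{test function} is a polynomial $\Phi(x,t)$ in the positions, with smooth periodic coefficients, such that some derivative $\partial_{x_d}^i\Phi$ with $i\ge1$ depends only on $t$ and is nonzero at $t=0$.

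Call $p\in E$ \emph{rough} if each $p_i$ has one-sided derivatives everywhere, and the sets on which they differ are dense and pairwise disjoint. Rough forcings are dense in $E$: add to a smooth $p_i$ a small absolutely convergent sum $\sum_j\epsilon_j|\sin\pi(t-t_{ij})|$. The next lemma uses the idea, known from control theory and from the observable noises of \cite{KNS}, that an irregular forcing generates Lie brackets.

\begin{lemma}\label{rough}
Let $p$ be rough, $z$ a visible connection and $\Phi$ a test function. If $Y_\Phi\equiv0$, then $\pi\xi(0)=0$. If $z$ is homoclinic, then $Z_\Phi(\omega,\cdot)\not\equiv0$ for every $\omega$.
\end{lemma}

\Proof Let $\langle F\rangle$ denote either of the functions of $t$ in (\ref{YZ}), and suppose that $\langle\Phi\rangle\equiv0$. We work on a short interval around $t=0$, with polynomials in $z$ whose coefficients are smooth in $t$. Let $\mathcal Z$ be the space of those with $\langle F\rangle\equiv0$.

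Let $D$ be the total time derivative along (\ref{sys}) with $p=0$. Every $\langle F\rangle$ is of class $C^1$, and
$$
\frac{d}{dt}\langle F\rangle=\langle DF\rangle+\sum_ip_i(t)\langle\partial_{y_i}F\rangle .
$$
For $F\in\mathcal Z$, comparison of the one-sided derivatives of this identity shows that $\langle\partial_{y_i}F\rangle$ vanishes on a dense set. Thus $\mathcal Z$ is invariant under all $\partial_{y_i}$, and hence under $D$.

Let $\mathfrak g$ be the Lie algebra of polynomials $G$ with $\{G,\mathcal Z\}\subset\mathcal Z$. It contains all $x_i$ and all functions of $t$. It is invariant under multiplication by functions of $t$, and under $D$, which is a derivation of the bracket. Hence it contains $y_d=Dx_d$ and $Dy_d$, and therefore $V_d'(x_d,t)$. Taking brackets with $y_d$ we find $x_d^2,x_d^3\in\mathfrak g$. Next,
$$
x_dy_d=\tfrac12Dx_d^2\in\mathfrak g,\qquad D(x_dy_d)=y_d^2-x_dV_d'-x_d\sum_{l\ne d}k_{dl}x_l\in\mathfrak g .
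$$
Under $\{x_dy_d,\cdot\}$ the monomial $y_d^2$ has eigenvalue $2$, and the other monomials here have negative eigenvalues. So $y_d^2\in\mathfrak g$.

The homogeneous polynomials of degree $j$ in $(x_d,y_d)$ form an irreducible module over the quadratic ones, and $\{x_d^3,y_d^j\}$ is nonzero and of degree $j+1$. By induction $\mathfrak g$ contains every polynomial $G(x_d,y_d)$. With $i$ as in the definition of a test function, we have $\partial_{x_d}^{i-1}\Phi\in\mathcal Z$, and so
$$
\{\partial_{x_d}^{i-1}\Phi,G\}=\partial_{x_d}^i\Phi\cdot\partial_{y_d}G\in\mathcal Z .
$$
Therefore $\mathcal Z$ contains every polynomial in $(x_d,y_d)$. By approximation, $\langle F\rangle(0)=0$ for every $C^1$ function $F(x_d,y_d)$.

Take $F$ supported in a small neighbourhood of $\pi z(0)$. By visibility, we get $dF(\pi z(0))\,\pi\xi(0)=0$ in the first case, so that $\pi\xi(0)=0$. In the second case we get $F(\pi z(0))=0$, which is absurd.\qed

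\begin{lemma}\label{KS}
Fix finitely many test functions. For $p\in X^d$ outside a negligible set, system (\ref{sys}) has the following properties.
\begin{itemize}
\item[(a)] No $1$-periodic solution has the multiplier $1$.
\item[(b)] Every bounded solution $\xi$ of the variational equation along a visible connection satisfies $\pi\xi(0)=0$.
\item[(c)] For every visible homoclinic connection, every $\omega$ and each of the given test functions $\Phi$, one has $Z_\Phi(\omega,\cdot)\not\equiv0$.
\end{itemize}
\end{lemma}

\Proof Solutions depend analytically on their initial values and on $p\in E$, and hyperbolic periodic solutions depend analytically on $p$. Consider the solutions on $[0,\infty)$, or on $(-\infty,0]$, which tend to a hyperbolic periodic solution. By the implicit function theorem in an exponentially weighted space, they form locally an analytic family in $p$ and finitely many real parameters. Countably many such families contain them all. A connection is described by matching two of them at $t=0$, and a bounded $\xi$ by matching their derivatives in the real parameters. Visibility and the inequalities $\xi\ne0$ and $\pi\xi(0)\ne0$ are open conditions.

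The failure of each property is thus described by countably many systems of the kind considered in Lemma \ref{transfer}. For (c), we include $\omega$ among the unknowns and use the equations $Z_\Phi(\omega,t)=0$ with rational $t$. It remains to exclude an analytic family of counterexamples over a ball of $E$.

For (c) this follows from Lemma \ref{rough}, because the ball contains a rough $p$.

For (a) and (b), differentiate the family of solutions $x(t;p)$ in a direction $q\in E$. The derivative $\eta$ is periodic in case (a) and bounded in case (b). It satisfies $\ddot\eta+\mathcal B(t)\eta=q$ with a symmetric matrix $\mathcal B$. The position part $\xi_x$ of $\xi$ satisfies $\ddot\xi_x+\mathcal B(t)\xi_x=0$. Integration by parts gives $\int\xi_x\cdot q\,dt=0$ for all $q\in E$.

In case (a), $\xi$ is a nonzero periodic solution and the integral is over a period, which is impossible. In case (b) the integral is over $\R$, and we get $Y_{x_d}\equiv0$. For a rough $p$, Lemma \ref{rough} gives $\pi\xi(0)=0$, a contradiction.\qed

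\begin{proposition}\label{homo}
For any $d\ge1$, any coefficients $a_{ij},k_{il}$, and every $p\in X^d$ outside a negligible set, system (\ref{sys}) has a hyperbolic $1$-periodic solution with a visible transverse homoclinic solution.
\end{proposition}

\Proof We use induction on $d$. For $d>1$ the induction hypothesis, applied to $K$, gives a hyperbolic periodic solution $w^0$ outside a negligible set of $p$. So the cylinder $\Lambda$ and the mapping $f$ of Section \ref{cyl} exist. For $d=1$ there is no variable $w$, and $\Lambda$ is a region of the phase plane. We may also assume (a) and (b) of Lemma \ref{KS}.

Choose a large $I_*$ with $\alpha(I_*)\in2\pi\Z$. In the window, $\Lambda$ is given by $w=w^0_I(0)+O(A_*^{-N})$ in $C^1$. By Proposition \ref{NF}, the map which sends the new values of $(\theta,\log I)$ on $\Lambda$ to the old ones is $C^1$-close to the identity. Hence $\pi$ is an embedding on this part of $\Lambda$.

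Let $h$ be the generating function of $f$. The minimum points of $h(\vartheta,\vartheta+\alpha(I_*))$ give fixed points of $f$ close to $I=I_*$. At these points
$$
\operatorname{tr}Df-2=\frac{h_{11}+2h_{12}+h_{22}}{-h_{12}}\ge0 ,
$$
where the subscripts denote partial derivatives. By (a) the inequality is strict, so they are hyperbolic and finite in number. By Aubry--Mather theory \cite[Section 5]{Ban}, each of them is joined to the next one around the annulus by a heteroclinic orbit of $f$. The KAM curves confine these orbits, so they give solutions of (\ref{sys}). By normal hyperbolicity they are connections, and they are visible because $\pi$ is injective.

A bounded solution $\xi$ of the variational equation along an orbit in $\Lambda$ has no strong stable or strong unstable component. So it is tangent to $\Lambda$. Along our connections, (b) gives $\pi\xi(0)=0$, and hence $\xi=0$. Thus $f$ has a cycle of transverse heteroclinic orbits. By the inclination lemma it has a transverse homoclinic orbit. The arguments just given show that this orbit is visible and is transverse in the whole phase space.\qed

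\subsection{Removal of the common invariant curves}

From now on we assume the hypothesis of Theorem \ref{B}. After renumbering the oscillators and shifting the time, we have $i=d$ and $k_{md}(0)\ne0$. Then
$$
\Phi_1=k(t)\cdot u,\qquad\Phi_2=k_{md}(t)\,V_m''(u_m,t)
$$
are test functions for the system $K$ of $m$ oscillators. We apply Proposition \ref{homo} and Lemma \ref{KS} to $K$. Outside a negligible set of $p$, we obtain a hyperbolic periodic solution $w^0$ and a transverse homoclinic solution $w^1$ for which
\begin{equation}\label{Z}
Z_{\Phi_1}(0,\cdot)\not\equiv0,\qquad Z_{\Phi_2}(\omega,\cdot)\not\equiv0\quad\mbox{for all }\omega\in\T .
\end{equation}
Since $Z_\Phi(\omega,t+1)=e^{-\ii\omega}Z_\Phi(\omega,t)$, these functions are already nonzero on $[0,1]$.

All this persists in a neighbourhood $\mathcal V\subset X^d$ of the given forcing. By separability it suffices to prove the conclusion of Theorem \ref{B} outside a negligible subset of $\mathcal V$. With $\ell$ from Lemma \ref{weight}, we put
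$$
\ell'=\ell+n+3,\qquad r=6n+7,
$$
and fix a large $N>3\ell'(3r+4)$. We shrink $\mathcal V$ so that $\Lambda$, $f$ and $S$ are defined for $I\ge I_0$ and all $p\in\mathcal V$.

\begin{lemma}\label{lower}
For $p\in\mathcal V$ outside a negligible set, $|\beta(I)|\ge A^{-\ell'}$ for all sufficiently large $I$.
\end{lemma}

\Proof Let $\beta_\ell(p)$ be the coefficient of $A^{-\ell}$ in the Taylor series of $I\beta(I)$. It is continuous in $p$, and the conclusion holds whenever $\beta_\ell(p)\ne0$.

Replace $p_d$ by $p_d+sq$. This does not change $K$, $w^0$ or $w^1$. Expanding $w_I^0$ and $w^1_I$ in (\ref{beta}), we see that $\beta_\ell$ is a finite sum of multilinear expressions in monomials of $h_1$ whose orders add up to $-\ell$. In particular, it is a polynomial in $s$.

Take $j$ from Lemma \ref{weight}. In an expression which contributes to the coefficient of $s^j$, the weights add up to $1$. So one of the monomials has weight $1$. Its degree in $s$ is then $j$ and its order is $-\ell$. Since all orders are negative, there is no other monomial. The coefficient of $s^j$ is therefore
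$$
-\frac{\ell c_2}{n+2}\int_0^1q(t)^jZ_{\Phi_1}(0,t)\,dt .
$$
By (\ref{Z}) and the density of $X$ in $C^0(\bS)$, we can choose $q\in X$ so that this number is nonzero for all $p$ near a given one. There $\beta_\ell$ has finitely many zeros on each line in the direction $(0,\dots,0,q)$.\qed

The next lemma verifies (A3). We use the mappings
$$
f_0=f,\qquad f_1=f\circ S
$$
of the Hamiltonian (\ref{cut}), in the coordinates $(\vartheta,J)$. They have the form (\ref{maps}) with $\alpha_0(J)=\alpha(I_*+J)$ and $\alpha_1(J)=(\alpha+\beta)(I_*+J)$. We take
$$
Q_j=-q_j(t)\cdot x,\qquad q_1,q_2\in X^d,
$$
where $x$ is the vector of the original positions. This corresponds to the forcing $p+\mu_1q_1+\mu_2q_2$. The bounds required of $Q$ hold if $\|q_j\|_{C^0}=O(A_*^{-1})$.

\begin{lemma}\label{curv}
Let $p$ satisfy the conclusion of Lemma \ref{lower}. For every sufficiently large $I_*$ there are $q_1,q_2\in X^d$ with $\|q_j\|_{C^0}=O(A_*^{-1})$ such that, for $\tau=0$,
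$$
|\sigma\cdot\widehat\kappa|\ge2|\beta(I_*)|^r\qquad\mbox{for all unit vectors }\sigma\in\R^2 .
$$
\end{lemma}

\Proof We write $I,A,\alpha,\beta$ for the values at $I_*$. The letter $c$ denotes positive constants independent of $I_*$.

\emph{Step 1: a formula for $\kappa$.} The Hamiltonian $\bar H$ has the solutions
$$
z^j(t;\theta)=\big(\theta+\Theta^j(t),I,w_I^j(t)\big),\qquad j=0,1 .
$$
We normalize them so that $\Theta^0(0)=0$ and $\Theta^1-\Theta^0\to0$ as $t\to-\infty$. Then $\Theta^0(t+1)=\Theta^0(t)+\alpha$, and $\Theta^1-\Theta^0\to\beta$ as $t\to+\infty$.

For $\tau=0$ we have $\dot I=-\mu\cdot Q_\theta$. Let $z_h(t)$ be the homoclinic solution in (N3), and let $z_-(t),z_+(t)$ be the solutions through $z$ and $S(z)$. Integrating $\dot I$ along them gives
$$
I(f(z))-I(z)=-\mu\cdot\int_0^1Q_\theta(z_-,t)\,dt,
$$
\begin{align*}
I(S(z))-I(z)={}&-\mu\cdot\int_{-\infty}^0\big(Q_\theta(z_h,t)-Q_\theta(z_-,t)\big)dt\\
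&-\mu\cdot\int_0^\infty\big(Q_\theta(z_h,t)-Q_\theta(z_+,t)\big)dt .
\end{align*}
By Remark \ref{comm}, $\kappa$ is the derivative of $I\circ f\circ S-I\circ S\circ f$ at $\mu=0$; the additional outer factor $f$ contributes equally to both terms. For $\mu=0$, the two compositions follow the homoclinic solutions $z^1(t;\theta)$ and $z^1(t-1;\theta+\alpha)$. These have the same asymptotics at both ends. So the integrals along $z_\pm$ cancel, and
$$
\kappa(\theta)=-\partial_\theta\int_\R\Big(Q(z^1(t;\theta),t)-Q(z^1(t-1;\theta+\alpha),t)\Big)dt .
$$

For a function $F(\theta,I,w,t)$ of period $1$ in $t$, put
$$
F^j(t)=\widehat F(I,w_I^j(t),t)\,e^{\ii\Theta^j(t)},\qquad
\mathcal M F(t)=\sum_{l\in\Z}\big(F^1(t+l)-e^{\ii\alpha}F^1(t+l-1)\big).
$$
Here $F^j(t)$ is the first Fourier coefficient of $F(z^j(t;\cdot),t)$. The series converges exponentially, $\mathcal MF$ has period $1$, and $\mathcal MF=O(A^a)$ if $F=\cO(A^a)$. The operator $\mathcal M$ annihilates functions of $t$ and commutes with multiplication by them. Moreover,
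\begin{equation}\label{MF}
\frac d{dt}\mathcal MF=\mathcal M\bar DF,\qquad\widehat\kappa=-\ii\int_0^1\mathcal MQ\,dt .
\end{equation}

\emph{Step 2: asymptotics of $\mathcal M$.} For $t\in[0,1]$ define
$$
\rho_l(t)=\left\{\begin{array}{ll}F^1(t+l)-F^0(t+l),&l<0,\\[0.1cm] F^1(t+l)-e^{\ii\beta}F^0(t+l),&l\ge0.\end{array}\right.
$$
Since $F^0(t+1)=e^{\ii\alpha}F^0(t)$, we have
$$
\mathcal MF(t)=(e^{\ii\beta}-1)F^0(t)+(1-e^{\ii\alpha})\sum_l\rho_l(t).
$$
Suppose that $\widehat F=A^a(\Phi(w,t)+\cO(A^{-1}))$. Then $A^{-a}\rho_l=O(e^{-c|l|})$ uniformly in $A$. By dominated convergence, as $A\to\infty$,
$$
\sum_l\rho_l(t)=A^ae^{\ii\Theta^0(t)}\big(Z_\Phi(\alpha,t)+o(1)\big)
$$
uniformly on $[0,1]$, where $Z_\Phi$ refers to $w^1$ and $w^0$.

We apply this to $x_d$ and to $V_m'=V_m'(x_m,t)$. By (\ref{pos}) and Taylor's formula at $[x_m]=u_m+\cO(A^{-1})$,
$$
\widehat{x_d}=A\big(\widehat C+\cO(A^{-1})\big),\qquad
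\widehat{V_m'}=A^{1-2n}\big(\widehat{C_2}\,\Phi_2+\cO(A^{-1})\big).
$$
Put $\eta=|e^{\ii\beta}-1|+|1-e^{\ii\alpha}|\ge|\beta|/2$ and $(\lambda_1,\lambda_2)=(e^{\ii\beta}-1,1-e^{\ii\alpha})/\eta$. Then
\begin{equation}\label{two}
\begin{array}{l}
\mathcal Mx_d=\widehat C\,A\,\eta\,e^{\ii\Theta^0}\big(\lambda_1+o(1)\big),\\[0.2cm]
\mathcal MV_m'=\widehat{C_2}\,A^{1-2n}\eta\,e^{\ii\Theta^0}\big(\lambda_1\Phi_2(w^0(t),t)+\lambda_2Z_{\Phi_2}(\alpha,t)+o(1)\big).
\end{array}
\end{equation}
Consider the pair of leading terms in the parentheses, for $\alpha\in\T$ and $|\lambda_1|+|\lambda_2|=1$. It ranges over a compact subset of $C^0([0,1],\mathbb C^2)$. By (\ref{Z}) this subset does not contain zero.

Since $\dot\Theta^0=c_1A^n(1+O(A^{-1}))$, the integral of $e^{2\ii\Theta^0}$ over any subinterval of $[0,1]$ is $O(A^{-1})$. Consequently
$$
\|\operatorname{Re}(e^{\ii\Theta^0}g)\|_{L^2}^2=\tfrac12\|g\|_{L^2}^2+o(1)
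$$
uniformly for $g$ in a compact subset of $C^0([0,1],\mathbb C)$. For a unit vector $\sigma$ write $\mathcal M_\sigma=\sigma_1\operatorname{Re}\mathcal M+\sigma_2\operatorname{Im}\mathcal M$. From (\ref{two}) we conclude that, uniformly in $\sigma$,
\begin{equation}\label{low}
\|\mathcal M_\sigma x_d\|_{L^2}+\|\mathcal M_\sigma V_m'\|_{L^2}\ge cA^{1-2n}|\beta| .
\end{equation}

\emph{Step 3: choice of $q_1,q_2$.} A forcing is paired only with the positions, so we express $V_m'$ through them. Let $\psi=\mathcal M_\sigma x$, a periodic function with values in $\R^d$. By (\ref{eom}) and (\ref{MF}),
$$
\ddot\psi_m+\mathcal M_\sigma V_m'+\sum_{l\ne m}k_{ml}\psi_l=O(A^{n-N}).
$$
The right side is $o(A^{1-2n}|\beta|)$. Hence (\ref{low}) gives $\|\psi\|_{H^2}\ge cA^{1-2n}|\beta|$ for the Sobolev norm on $\bS$. Since $\bar D^jx=\cO(A^{jn+1})$, we also have $\|\psi\|_{H^3}=O(A^{3n+1})$. The interpolation inequality $\|\psi\|_{H^2}^3\le\|\psi\|_{L^2}\|\psi\|_{H^3}^2$ yields
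$$
\|\mathcal M_\sigma x\|_{L^2}\ge c|\beta|^3A^{1-12n}.
$$

Take first $q_1=A^{-2}\operatorname{Re}\mathcal Mx$ and $q_2=A^{-2}\operatorname{Im}\mathcal Mx$, which are $O(A^{-1})$. By (\ref{MF}),
$$
|\sigma\cdot\widehat\kappa|=A^{-2}\Big|\int_0^1\mathcal M_\sigma x\cdot\mathcal Mx\,dt\Big|\ge A^{-2}\|\mathcal M_\sigma x\|_{L^2}^2\ge c|\beta|^6A^{-24n}.
$$
Since $\beta=O(A^{-4})$, this is at least $c|\beta|^{6n+6}$, which exceeds $3|\beta|^r$ for large $A$. Finally we replace $q_1,q_2$ by sufficiently close uniform approximations from $X^d$.\qed

\begin{proposition}\label{none}
For $p\in\mathcal V$ outside a negligible set there is $I_1(p)$ such that $f$ and $S$ have no common invariant curve in $I\ge I_1(p)$.
\end{proposition}

\Proof For rational $I_*\ge I_0+10$, let $B(I_*)$ be the set of $p\in\mathcal V$ for which $f$ and $S$ have a common invariant curve in $|I-I_*|\le A_*^{-N/3}$. By the Lipschitz bound in Birkhoff's theorem and the Arzel\`a--Ascoli theorem, $B(I_*)$ is closed in $\mathcal V$.

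Let $p$ satisfy the conclusion of Lemma \ref{lower}. We claim that, for each sufficiently large $I_*$, the set $B(I_*)$ is negligible in a neighbourhood of $p$.

Take $q_1,q_2$ from Lemma \ref{curv}; they are linearly independent. For $\tilde p$ close to $p$, write the system with forcing $\tilde p+\mu_1q_1+\mu_2q_2$ in the variables of Proposition \ref{NF} which belong to $p$. Where $\zeta=1$, its Hamiltonian is (\ref{cut}) with $\tau=A_*^{-N}$ and with $R$ replaced by $R-(\tilde p-p)\cdot x$. If $\tilde p$ is close enough to $p$, this remainder and its derivatives in $(\theta,I,w)$ are still $O(A_*^{-N})$ in the window.

We check the hypotheses of Theorem \ref{A} for $f_0$ and $f_1$. The twist condition holds for small $\mu$. By (N4), (A1) holds with $C_0$ independent of $I_*$. The number $\beta=\beta(I_*)$ is nonzero and tends to $0$ as $I_*\to\infty$. By the choice of $N$,
$$
A_*^{-N/3}=o(\delta),\qquad\delta=|\beta|^{3r+4}.
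$$
So (A2) holds. Passing from $\tau=0$ to $\tau=A_*^{-N}$ changes $\kappa$ by $O(A_*^{-N})$, so (A3) follows from Lemma \ref{curv}.

Suppose that $\tilde p+\mu_1q_1+\mu_2q_2\in B(I_*)$, with $\tilde p-p$ and $\mu$ small. The canonical transformation is continuous in the forcing. By the uniqueness in (N1) and (N3), the corresponding curve is therefore a common invariant Lipschitz graph of $f_0$ and $f_1$ in $|J|\le\delta$. By Theorem \ref{A}, such $\mu$ form a set of measure zero near $0$. This is true for every $\tilde p$ in a neighbourhood of $p$. In that neighbourhood, $B(I_*)$ thus meets each translate of the plane spanned by $q_1,q_2$ in a set of measure zero. The claim is proved.

Let $B'(I_*)$ consist of the points of $B(I_*)$ near which $B(I_*)$ is negligible. It is a negligible set. Let $p$ satisfy the conclusion of Lemma \ref{lower} and belong to none of the countably many sets $B'(I_*)$. By the claim, $p\notin B(I_*)$ for all large rational $I_*$. By Lemma \ref{flat}, every sufficiently high invariant curve of $f$ lies in a strip $|I-I_*|\le A_*^{-N/3}$ with rational $I_*$. The proposition follows.\qed

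\subsection{Construction of the unbounded solutions}

Fix $p$ as in Proposition \ref{none}, and let $P$ now denote the time-one map of (\ref{sys}). For a large integer $j$, let $\mathcal K_j\subset\Lambda$ be the union of the KAM curves contained in $|I-j|<1/4$. Put
$$
\mathcal N_j=\{|I-j|<3,\ |w|<\varrho\},
$$
where $\varrho$ is fixed and larger than $1+\sup|w^0|+\sup|w^1|$. We say that an open set $\mathcal U\subset\mathcal N_j$ is \emph{at level $j$} if it meets a local stable fibre $W^s_{loc}(z)$ with $z\in\mathcal K_j$.

We use the inclination lemma for normally hyperbolic manifolds \cite{Sab,GLS}. Suppose that an $m$-dimensional disc $\Delta_0$ meets $W^u(\Lambda)$ transversally at a point of $W^u(z)$. Then there are discs $\Delta_{l+1}\subset P^{-1}(\Delta_l)$ through the backward iterates of this point such that the distance between $\Delta_l$ and $W^s_{loc}(f^{-l}(z))$ tends to zero. We combine it with Poincar\'e recurrence, as in \cite{GT,GLS}.

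\begin{lemma}\label{step}
Let $j$ be large, let $j'=j\pm1$, and let $\mathcal U$ be at level $j$. Then some orbit segment of $P$ starts in $\mathcal U$, stays in $\mathcal N_j$, and ends on $W^s_{loc}(z')$ for some $z'\in\mathcal K_{j'}$.
\end{lemma}

\Proof Let $\mathcal U^+$ be the union of all orbit segments which start in $\mathcal U$ and stay in $\mathcal N_j$. It is open. Let $\Lambda'\subset\Lambda$ be the open annulus between a curve of $\mathcal K_{j-2}$ and a curve of $\mathcal K_{j+2}$, and put
$$
\Omega=\{z\in\Lambda':\ W^s_{loc}(f^l(z))\cap\mathcal U^+\ne\emptyset\ \mbox{for some }l\ge0\}.
$$
This set is open and invariant under $f$. It meets a KAM curve $\Gamma\subset\mathcal K_j$. Since all orbits on $\Gamma$ are dense, it contains $\Gamma$.

Let $z\in\Omega$ be recurrent for $f^{-1}$, and suppose that $S(z)\in\Lambda'$. Apply the inclination lemma to a small disc $\Delta_0\subset W^s(S(z))$ around the homoclinic point given by (N3). The discs $\Delta_l$ and the forward images of $\Delta_0$ may be taken in $\mathcal N_j$. By recurrence, the $\Delta_l$ accumulate on the local stable fibre of each point of the orbit of $z$. So one of them meets $\mathcal U^+$. Then $\Delta_0$ meets $\mathcal U^+$, and hence $S(z)\in\Omega$.

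Almost every point of $\Lambda'$ is recurrent for $f^{-1}$. Thus almost every point of $S(\Omega)\cap\Lambda'$ belongs to $\Omega$. Let $\widetilde\Omega$ be the set of points which can be reached from $\Omega$ by applying $f$ and $S$ finitely many times without leaving $\Lambda'$. It follows that $\widetilde\Omega\setminus\Omega$ has measure zero.

By Proposition \ref{none} and Lemma \ref{pseudo}, applied in the window with $I_*=j$, the set $\widetilde\Omega$ meets every curve of $\mathcal K_{j'}$. It is open and $f(\widetilde\Omega)\subset\widetilde\Omega$, so it contains these curves. Since they fill a set of positive area, $\Omega$ meets $\mathcal K_{j'}$.\qed

We can now finish the proof. Let $j_0,j_1,\dots$ be any sequence of sufficiently large integers with $|j_{\nu+1}-j_\nu|=1$. Start with $\mathcal U_0=\mathcal N_{j_0}$ and $l_0=0$. Suppose that $P^{l_\nu}(\mathcal U_\nu)$ is at level $j_\nu$. Apply Lemma \ref{step} to this set and take a small neighbourhood of the orbit segment obtained. This gives $l_{\nu+1}>l_\nu$ and a nonempty open set $\mathcal U_{\nu+1}$ with compact closure in $\mathcal U_\nu$, such that
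$$
P^l(\mathcal U_{\nu+1})\subset\mathcal N_{j_\nu}\qquad\mbox{for }l_\nu\le l\le l_{\nu+1},
$$
and $P^{l_{\nu+1}}(\mathcal U_{\nu+1})$ is at level $j_{\nu+1}$.

The sets $\mathcal U_\nu$ have a common point. Along the solution through it, $w(t)$ is bounded for $t\ge0$, and $|I(t)-j_\nu|<4$ for $l_\nu\le t\le l_{\nu+1}$. By Proposition \ref{NF}, the first $d-1$ oscillators stay bounded in the original variables, and the original action of the last one is comparable to $I(t)$.

The choice $j_\nu=j_0+\nu$ gives the first solution of Theorem \ref{B}. An unbounded sequence which returns to $j_0$ infinitely often gives the second. Theorem \ref{B} is proved.\qed

\begin{remark}
Proposition \ref{NF} applies along the escaping solution with every $N$, and gives $\dot I=O(A^{-N})$ in the corresponding variables. Hence its energy is $o(t^\epsilon)$ for every $\epsilon>0$. By contrast, the escaping solutions which rough coefficients produce in \cite{Lai} grow like a power of $t$.
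\end{remark}

\end{document}
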